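# The Hamilton–Tian conjecture for log Fano pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normalized Kähler–Ricci flow on any klt log Fano pair satisfies Perelman's bounds on the Ricci potential, scalar curvature and diameter. We also prove that it converges in the Gromov–Hausdorff sense to the Kähler–Ricci soliton on the canonical degeneration of the pair. No stability or smoothability is assumed. In particular, this determines the limit of the conical Kähler–Ricci flow on a Fano manifold when no conical Kähler–Einstein metric exists.

## 1. Introduction

A *log Fano pair* $(X,B)$ consists of a normal projective variety $X$ of dimension $n$ and an effective $\mathbb Q$-divisor $B$, such that $(X,B)$ is klt and $L=-(K_X+B)$ is ample. Put $X^\circ=X_{\rm reg}\setminus\operatorname{Supp}B$ and $dd^c=i\partial\bar\partial$. The normalized Kähler–Ricci flow

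$$\partial_t\omega_t=-\operatorname{Ric}(\omega_t)+\omega_t+2\pi[B],\qquad \omega_t\in2\pi c_1(L),\tag{1.1}$$

exists for all time from any continuous initial potential. It is smooth on $X^\circ$ for $t>0$ [ST, BG, GLZ].

### Previous results

* **Fano manifolds with $B=0$.** Perelman bounded the Ricci potential, scalar curvature and diameter [SeT]. The Hamilton–Tian conjecture, that the flow converges to a singular soliton, was proved by Tian–Zhang [TZ] for $n\le3$ and by Chen–Wang [CW] and Bamler [Ba] in general; see also [WZ]. The limit was identified algebraically in [CSW, DS, HL2].
* **The algebraic problem.** Building on Han–Li [HL1, HL2], Blum–Liu–Xu–Zhuang [BLXZ] showed that every log Fano pair has a canonical two-step degeneration to a pair $(Y,B_Y)$ carrying a soliton $\omega_Y$. Their theorem does not involve the flow, and they remark that the analytic arguments seem hard to extend to singular pairs.
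* **Singular flows.** Song–Tian conjectured Gromov–Hausdorff convergence to a soliton on singular Fano varieties [ST, Conjecture 6.7 of the arXiv version]. Weak convergence is known when the Mabuchi functional is proper [BBEGZ].
* **Conical flows.** For a Fano manifold and a smooth divisor proportional to $-K_X$, Liu–Zhang proved Perelman's estimates. They also proved convergence when a conical Kähler–Einstein metric exists at the same or a nearby angle and no holomorphic vector field is tangent to the divisor [LZ1, LZ2]. The unstable case was understood for $n=1$ [MRS, PSSW].
* **Fixed singular metrics.** Guo–Song–Sturm [GSS] recently proved the RCD property on klt varieties under a lower Ricci bound, and a partial $C^0$ estimate under two-sided Ricci bounds. Such bounds are not available along (1.1).

### New results

Let $\mathcal P(X)$ be the space of continuous psh metrics $\phi$ on $L$, and write $\omega_\phi=dd^c\phi$. Let $\mathrm{MA}(\phi)$ and $\mu_\phi$ be the probability measures proportional to $\omega_\phi^n$ and to the adapted measure $e^{-\phi}$. The Ricci potential is $u=\log(\mathrm{MA}(\phi)/\mu_\phi)$. When $\omega_\phi$ is Kähler on $X^\circ$, it satisfies $\operatorname{Ric}(\omega_\phi)+dd^cu=\omega_\phi$ there.

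**Theorem A.** *Let $(X,B)$ be any log Fano pair, and let $\omega_t=dd^c\phi_t$ solve (1.1) with $\phi_0\in\mathcal P(X)$.*

1. *There is a constant $C$ such that, for all $t\ge1$, on $X^\circ$,*
$$|u_t|+|\nabla u_t|+|\operatorname{Scal}(\omega_t)|+\operatorname{diam}(X^\circ,\omega_t)\le C.$$
2. *There are an integer $k$ and embeddings $\iota_t:X\to\mathbb P^{N-1}$ by $|kL|$ such that $\iota_t(X,B)\to(Y,B_Y)$, and $\omega_t\to\omega_Y$ smoothly on compact subsets of $Y^\circ$. For $t\geq 1$ they satisfy the partial $C^0$ estimate $\operatorname{osc}(\phi_t-\iota_t^*\phi_{FS})\le C$, and $\omega_t\ge C^{-1}\iota_t^*\omega_{FS}$.*
3. *As $t\to\infty$, the metric completion of $(X^\circ,\omega_t)$ converges in the Gromov–Hausdorff sense to the metric completion of $(Y^\circ,\omega_Y)$.*

The limit is thus independent of the initial metric. By [BLXZ], it is Kähler–Einstein exactly when $(X,B)$ is K-semistable.

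Taking $B=(1-\beta)D$ and rescaling, Theorem A applies to the conical flows of [LZ2] for every rational $\beta$ with $-(K_X+B)$ ample. No Kähler–Einstein metric need exist, vector fields are allowed, and $D$ may be singular as long as the pair is klt.

We deduce Theorem A from a rigidity statement for the functional
$$H(\phi)=\operatorname{Ent}(\mu_\phi\,|\,\mathrm{MA}(\phi))\in[0,\infty],$$
which was studied on manifolds in [He, DS, Hi]. Put $h=H(\phi_Y)$, where $\omega_Y=dd^c\phi_Y$.

**Theorem B.** *We have $\inf_{\mathcal P(X)}H=h$. Let $\phi_i$ be any minimizing sequence, and embed $X$ by an $L^2(k\phi_i,\mu_{\phi_i})$-orthonormal basis of $H^0(X,kL)$. After unitary transformations, the embedded pairs converge to $(Y,B_Y)$, and $\phi_i\to\phi_Y$ in $L^1_{\rm loc}(Y^\circ)$ modulo constants.*

We do not treat irrational boundary coefficients. We also make no claim about the local structure of the metric completions at singular points.

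### Method

The proof uses neither Perelman's entropy nor any compactness theory of Cheeger–Colding or Bamler type. It starts from the algebraic limit $Y$ and has three parts.

* A least-action inequality shows that every flow minimizes $H$, and that the sublevel sets of $H$ are connected.
* Near $(Y,\phi_Y)$, in a weak topology, every minimizing sequence converges to $(Y,\phi_Y)$. Hence low sublevel sets cannot cross the boundary of a neighbourhood of $(Y,\phi_Y)$. Continuity arguments of this kind appear in [TZZZ, LZ2].
* New interior estimates for the singular flow turn weak convergence into geometric convergence.

## 2. Set-up and quoted results

We often write $Z$ for a log Fano pair $(Z,B_Z)$. If $Z\subset\mathbb P^{N-1}$ is embedded by $|kL|$, put
$$\phi_{FS}=\tfrac1k\log|z|^2,\qquad \omega_{FS}=dd^c\phi_{FS},\qquad \nu=\nu_Z=\mu_{\phi_{FS}}.$$
We identify a metric $\phi=\phi_{FS}+\varphi$ with the $\omega_{FS}$-psh function $\varphi$. Up to time-dependent constants, (1.1) is
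$$\dot\varphi=\log\frac{\mathrm{MA}(\varphi)}{\nu}+\varphi.\tag{2.1}$$
Along it, $u=\dot\varphi+\log\int e^{-\varphi}d\nu$.

### Pluripotential theory

**(P1)** [EGZ, CGZ, GGZ]. A probability measure with density in $L^p(\nu)$, $p>1$, equals $\mathrm{MA}(\varphi)$ for a bounded $\varphi$. This $\varphi$ is continuous and unique up to a constant. Every element of $\mathcal P(Z)$ is a uniform limit of restrictions of smooth $\omega_{FS}$-psh functions on $\mathbb P^{N-1}$.

**(P2)** [ST, BG, GLZ]. For $\varphi_0\in\mathcal P(Z)$, equation (2.1) has a unique solution that is bounded on finite time intervals, is smooth on $Z^\circ\times(0,\infty)$, and tends uniformly to $\varphi_0$. We call it the *flow* from $\varphi_0$. It dominates every bounded pluripotential subsolution with smaller initial value. In particular, two flows satisfy $\|\varphi_t-\varphi_t'\|_\infty\le e^t\|\varphi_0-\varphi_0'\|_\infty$.

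### Solitons and filtrations

A *soliton* is a metric $\phi\in\mathcal P(Z)$, smooth and Kähler on $Z^\circ$, such that $\nabla^{1,0}u$ extends to an element of $\operatorname{Lie}\operatorname{Aut}(Z,B_Z)$.

For a linearly bounded multiplicative filtration $\mathcal F$ of $R(Z)=\bigoplus_m R_m$, where $R_m=H^0(Z,mkL)$, set
$$H^{\rm NA}(\mathcal F)=L^{\rm NA}(\mathcal F)+\log\int e^{-\lambda}\,d\mathrm{DH}_{\mathcal F}(\lambda).$$
The measure $\mathrm{DH}_{\mathcal F}$ depends only on the jumping numbers. The number $L^{\rm NA}(\mathcal F)+1$ is a limit of log canonical thresholds on $Z\times\mathbb A^1$, defined by the base ideals of $\mathcal F$ [BLXZ, §2]. Two filtrations are *equivalent* if their $d_1$-distance is zero.

We use the following results of [HL1, HL2, BLXZ], together with [BW] for solitons.

**(K1)** Any two minimizers of $H^{\rm NA}$ are equivalent after a translation.

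**(K2)** On $X$ there is a finitely generated minimizer $\mathcal F$. It degenerates $(X,B)$ to a K-semistable log Fano triple $(W,B_W,\xi)$. The weight filtration of $\xi$ on $W$ has the same DH measure and the same value of $H^{\rm NA}$ as $\mathcal F$.

**(K3)** Up to isomorphism, exactly one K-polystable triple $(Y,B_Y,\xi)$ is the central fibre of a $\xi$-equivariant special test configuration of $W$.

**(K4)** A triple admits a soliton if and only if it is K-polystable. In that case the soliton is unique up to automorphisms and constants, the automorphism group of the triple is reductive, and the weight filtration minimizes $H^{\rm NA}$.

For a Hermitian matrix $\zeta$, put $\theta_\zeta=\langle\zeta z,z\rangle/(k|z|^2)$ and
$$\mathcal H(Z,\zeta)=-\int\theta_\zeta\,d\nu_Z-\log\int_Z e^{-\theta_\zeta}\,\mathrm{MA}(\phi_{FS}).$$
Suppose $\zeta$ preserves $Z$, and let $\mathcal F_\zeta$ be its weight filtration. Then $\mathcal H(Z,\zeta)=-H^{\rm NA}(\mathcal F_\zeta)$. The two integrals can be computed with any bounded invariant psh metric and its Hamiltonian [BW, HL1]. If $\zeta$ induces the vector field of a soliton $\phi$, then $u$ is that Hamiltonian up to a constant. Hence
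$$H(\phi)=\mathcal H(Z,\zeta)=-\min H^{\rm NA}_Z.\tag{2.2}$$

Fix $k$ sufficiently divisible that both degenerations take place in $\mathbb P^{N-1}$, where $N=h^0(X,kL)$. We may choose coordinates with the following properties.

* The matrix $\xi$ is real and diagonal, and its weight filtration on linear forms is $\mathcal FR_1$.
* With $g_t=e^{t\xi/2}$, we have $g_tX\to W$ as $t\to\infty$.
* $Y$ is the limit of $W$ under a one-parameter subgroup of the centralizer $G_\xi$ of $\xi$ in $G=GL_N(\mathbb C)$.
* The coordinates are orthonormal for $L^2(k\phi_Y,\mu_{\phi_Y})$.

The last property can be arranged by an element of $G_\xi$, because the weight spaces are orthogonal. By (P2), the flow from $\omega_Y$ is $g_t^*\omega_Y$.

## 3. Interior estimates for the singular flow

Write $\Delta f=\operatorname{tr}_\omega dd^cf$, $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$, $\Box=\partial_t-\Delta$ and $v=\dot\varphi$. Unlabelled integrals are taken against $\omega^n$ in space and $dt$ in time.

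**Proposition 3.1.** *Let $\varphi$ be a flow on $Z\times[0,T]$ with $|\varphi|\le M$, and let $I\subset(0,T)$ be a compact interval. Then on $Z^\circ\times I$,*
$$|v|+|\nabla v|+|\Delta v|+\operatorname{tr}_\omega\omega_{FS}\le C(n,k,M,T,I).$$

**Proposition 3.2.** *In the same setting, let $I=[t_0,t_1]$ and $f_0\in C_c^\infty(Z^\circ)$. There is a solution of $\Box f=f$ on $Z^\circ\times(t_0,t_1]$ that tends uniformly to $f_0$ as $t\downarrow t_0$, satisfies $|f|\le e^{t-t_0}\sup|f_0|$, and obeys*
$$\int\big(e^{-(t-t_0)/2}|\nabla f|-\lambda\big)_+\,\omega_t^n\le C(n,k,M,T,I)\int\big(|\nabla f_0|-\lambda\big)_+\,\omega_{t_0}^n$$
*for every $\lambda>0$.*

The difficulty is that smooth approximations on a resolution are twisted flows whose twisting form has a large negative part. This negative part is small in $L^1$, as in the elliptic setting of [Sz, C+]. We therefore arrange every differential inequality to have an error that is small in $L^1$. The logarithmic truncation in Step 3 is related to the logarithmic gradient estimate for eigenfunctions in [GSS].

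### The approximation

Let $\tilde Z\to Z$ be a log resolution that is an isomorphism over $Z^\circ$, and let $\tilde\omega$ be a Kähler form on it. Let $E_j=\{s_j=0\}$ be the components of $\tilde Z\setminus Z^\circ$. Choose Hermitian metrics with $|s_j|\le1/2$ and curvature $\Theta_j$.

By Kodaira's lemma there is a function $\rho\le0$, smooth on $Z^\circ$ and tending to $-\infty$ along $\bigcup E_j$, with $\omega_{FS}+dd^c\rho\ge c\tilde\omega$. Integration by parts gives $\int_{\{\rho>-2j\}}|\nabla\rho|^2\le Cj$. Hence there are cutoffs $\chi_j=\chi(\rho/j)\uparrow1$, compactly supported in $Z^\circ$, with
$$\int|\nabla\chi_j|^2\,\omega_t^n\to0\quad\text{uniformly in }t.\tag{3.1}$$

Write $\nu=\prod|s_j|^{2c_j}dV$, with $dV$ a smooth volume form and $c_j>-1$. Since $B_Z\ge0$, we have $c_j>0$ only when $E_j$ is exceptional.

In (2.1), replace $\nu$ by $\nu_\epsilon=\prod(|s_j|^2+\epsilon)^{c_j}dV$, replace $\omega_{FS}$ by $\omega_{FS}+\epsilon\tilde\omega$, and approximate the initial value uniformly by smooth Kähler potentials. This is the construction behind (P2). The resulting smooth flows are uniformly bounded and converge to $\varphi$ in $C^\infty_{\rm loc}(Z^\circ\times(0,T])$ [ST, BG]. In Steps 1–3 we work with these flows and omit the index $\epsilon$ from them.

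Put $q_\epsilon=\epsilon+\sum_j\epsilon/(|s_j|^2+\epsilon)$. Then
$$\Theta_{j,\epsilon}:=\Theta_j+dd^c\log(|s_j|^2+\epsilon)\ge-Cq_\epsilon\tilde\omega.$$
For a suitable $C'$, the form $\gamma_\epsilon=\sum_{c_j>0}c_j\Theta_{j,\epsilon}+C'q_\epsilon\tilde\omega$ is therefore nonnegative, and
$$\partial_t\omega+\operatorname{Ric}(\omega)-\omega=-\sum_jc_j\Theta_{j,\epsilon}-\epsilon\tilde\omega\ge-\gamma_\epsilon.$$
We claim that $\kappa=\operatorname{tr}_\omega\gamma_\epsilon$ satisfies
$$\int\kappa\le C/|\log\epsilon|.\tag{3.2}$$
For exceptional $E_j$ we have $E_j\cdot[\omega_{FS}+\epsilon\tilde\omega]^{n-1}=O(\epsilon)$. Next, $q_\epsilon\le C(1-\sum\log|s_j|)/|\log\epsilon|$. Finally, $\int(-\log|s_j|)\,\tilde\omega\wedge\omega^{n-1}\le C$ by the Chern–Levine–Nirenberg inequality. This proves (3.2).

The constant in (3.2) depends on the resolution. This is harmless, because it only enters errors that tend to zero.

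### Proof of Proposition 3.1

Each step shortens the time interval slightly. In each step we translate time and call the current interval $[0,T]$.

**Step 1: $|v|\le C$ and $\Delta v\le C$.** We have $\partial_t\omega^n=\Delta v\,\omega^n$ and
$$\Box v=v,\qquad \Box\varphi\ge v-n+\operatorname{tr}_\omega\omega_{FS},\qquad \Box\Delta v=\Delta v-|\nabla\bar\nabla v|^2.$$
The first two relations give $\Box\big((1-e^{-t})v-\varphi-nt\big)\le0$, which bounds $v$ above. The third gives $\Delta v\le n/(1-e^{-t})$.

Consequently $\dot v\le v+C$ for $t$ bounded away from $0$. Integrating twice,
$$\varphi_{t+\tau}-\varphi_t\le(e^\tau-1)(v_t+C),$$
which bounds $v$ below. All these constants depend only on $n$, the time intervals and the sup norm of the potentials.

The Monge–Ampère densities are now bounded in some $L^p(dV)$ with $p>1$. The stability estimate of [EGZ] and Hartogs' lemma show that, away from $t=0$ and for small $\epsilon$, the approximating potentials are bounded by $M+1$. Repeating the argument gives constants of the asserted form.

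The bound $\Delta v\le C$ yields an **$L^1$ maximum principle**. If $\Box F\le e$ on $\{F>0\}$, where $e\ge0$, then
$$\int F_+(t)\le e^{Ct}\Big(\int F_+(0)+\iint e\Big).\tag{3.3}$$

**Step 2: the trace.** Let $\Lambda=\operatorname{tr}_\omega\omega_{FS}$. The Chern–Lu inequality for the map to $\mathbb P^{N-1}$ gives $\Box\log\Lambda\le C_0\Lambda+\kappa$, with $C_0=C_0(k)$. Take
$$F=t\log\Lambda-(TC_0+1)(\varphi+M+1)-C_1t.$$
For $C_1$ large, $\Box F\le T\kappa$, and $F_+(0)=0$. By (3.2) and (3.3), $F\le0$ in the limit $\epsilon\to0$.

**Step 3: the gradient.** Let $f$ be any solution of $\Box f=f$. Put $w=|\nabla f|$, $a=|\nabla\nabla f|$ and $b=|\nabla\bar\nabla f|$. Bochner's formula and the Kato inequality give
$$\Box w^2\le-a^2-b^2+(1+\kappa)w^2,\qquad |\nabla w|\le\tfrac12(a+b).$$
For $\delta>0$, set $w_\delta=\delta^{-1}\log(1+\delta w)$ and $p=(1+\delta w)^{-1}$. Where $w>0$,
$$\Box w_\delta\le\frac p{4w}\big[(1-p)(a+b)^2-(a-b)^2\big]+\frac{1+\kappa}2\,pw.$$
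The bracket equals $-p(a+b)^2+4b(a+b)-4b^2$, so it is at most $4b^2(p^{-1}-1)=4\delta wb^2$. Also $pw\le\min(w_\delta,\delta^{-1})$. Therefore
$$\Box w_\delta\le\tfrac12w_\delta+\delta b^2+\frac\kappa{2\delta}.\tag{3.4}$$

We control $b$ by the following observation. Since
$$(\partial_t+\Delta+\Delta v)e^{-v/2}=e^{-v/2}\big(\tfrac14|\nabla v|^2-\tfrac12v\big)\ge-Ce^{-v/2},$$
differentiating $\int ye^{-v/2}$ in time shows that
$$y\ge0\ \text{ and }\ \Box y\ge b^2-C\quad\Longrightarrow\quad\iint b^2\le C\Big(1+\int y(T)\Big).\tag{3.5}$$

Now take $f=v$ and $y=C-\Delta v\geq 0$. Since $\int\Delta v=0$, (3.5) gives $\iint b^2\le C$. With $\delta=|\log\epsilon|^{-1/2}$, the last two terms of (3.4) tend to zero in $L^1$.

We have $\Box v^2=2v^2-2w^2$ and $w_\delta\le w$. So for large $C_1$, the function
$$F=tw_\delta+v^2-C_1(1+t)$$
satisfies $F(0)\le0$, and $\Box F\le T(\delta b^2+\kappa/2\delta)$ on $\{F>0\}$. By (3.3), the limit flow satisfies $t|\nabla v|\le C$.

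**Step 4: the scalar curvature.** We now work with the singular flow on $Z^\circ$. Put $S=-\Delta v\ge-C$ and $Q=|\nabla v|^2\le C$. Then
$$\Box S=S+b^2,\qquad \Box Q=Q-a^2-b^2.$$
Testing the second equation with $\chi_j^2$ shows that $a$, $b$ and $\nabla Q$ are square integrable in space-time.

Since $\nabla v$ is bounded, (3.1) justifies integrating $dd^cv\wedge\omega^{n-1}$ and $(dd^cv)^2\wedge\omega^{n-2}$ by parts. This gives
$$S\in L^1\text{ and }\int S=0\ \text{ for every }t,\qquad \int S^2=\int b^2\ \text{ for a.e. }t.\tag{3.6}$$
For $n=1$ the last identity holds pointwise.

Let $\Psi_K(0)=0$ and $\Psi_K'(x)=(1-x/K)_+$. Test the equation for $S$ with $\chi_j^2\Psi_K'(S)$ and let $j\to\infty$. We obtain
$$\frac1{2K}\iint_{\{S<K\}}|\nabla S|^2\le\Big[\int\Psi_K(S)\Big]_0^T+\iint\big(S\Psi_K(S)-\Psi_K'(S)(S+b^2)\big).$$
By (3.6) and dominated convergence, the right side tends to zero as $K\to\infty$.

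Now set $F=S+2Q-C_1/(t+\delta)$, with $0<\delta<1$. Since $\Box(S+2Q)\le S+2Q-S^2/n$, we have $\Box F\le0$ on $\{F>0\}$ for a large $C_1$ independent of $\delta$. The previous estimate gives
$$\iint_{\{F<K\}}|\nabla F|^2=o(K).$$
Let $\eta_K$ be the piecewise linear function supported on $[0,2K]$ and equal to $1$ on $[1,K]$. Test $\Box F\le0$ with $\chi_j\eta_K(F)$, and let $j\to\infty$. The only unfavourable gradient term is $K^{-1}\iint_{\{K<F<2K\}}|\nabla F|^2$, which tends to zero as $K\to\infty$. With $\Phi(x)=\int_0^x\min(s_+,1)\,ds$, we conclude that
$$\int\Phi(F(t))\le C\int F_+(0).$$
The right side tends to zero as $\delta\to0$, because $S(0)\in L^1$. Hence $S+2Q\le C_1/t$. ∎

By Proposition 3.1 and (P1), a flow remains in $\mathcal P(Z)$.

### Proof of Proposition 3.2

Restart each approximating flow at time $t_0$ from $\varphi_{t_0}+sf_0$, where $0\le s\le s_0$ and $s_0$ is small. Call the result $\varphi^s$. The perturbation is compactly supported in $Z^\circ$. So the bounds on $\varphi^s$ and $v^s$, and the upper bound on $\Delta v^s$, hold at $t_0$ and propagate by the maximum principle. Thus (3.2)–(3.5) hold for $\varphi^s$ on $[t_0,t_1]$.

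These metrics also have a uniform lower bound on compact subsets of $Z^\circ$, up to time $t_0$. To see this, put
$$J=\log\operatorname{tr}_\omega\tilde\omega+\sum_{c_j>0}c_j\log(|s_j|^2+\epsilon).$$
The Chern–Lu inequality gives $\Box J\le C\operatorname{tr}_\omega\tilde\omega$. Hence
$$\Box\big((t-t_0/2)J+C_1(\rho-\varphi)\big)\le C$$
for large $C_1$. Apply the maximum principle first to the unperturbed flow on $[t_0/2,t_0]$, and then to $\varphi^s$.

Let $f=\partial_s\varphi^s$ and $y=-\partial_s^2\varphi^s$. They satisfy
$$\Box f=f,\quad f(t_0)=f_0,\qquad \Box y=y+b^2,\quad y(t_0)=0.$$
So $y\ge0$ and $|f|\le e^{t-t_0}\sup|f_0|$. Since $y=-\partial_sf$, we get $\int_0^{s_0}y\,ds\le C$ pointwise. As $\omega^n\le C\nu_\epsilon$, (3.5) gives
$$\int_0^{s_0}\Big(\iint b^2\Big)ds\le C.$$

Put $\ell=|\log\epsilon|$. Choose $s\in[0,\ell^{-1/4}]$ with $\iint b^2\le C\ell^{1/4}$, and take $\delta=\ell^{-1/2}$. The errors in (3.4) then tend to zero in $L^1$. Apply (3.3) to $F=e^{-(t-t_0)/2}w_\delta-\lambda$. Since $s\to0$, the constant in (3.3) is independent of $f_0$ in the limit.

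By the local metric bounds and interior estimates [ShW], $\varphi^s$ converges smoothly to the singular flow on $Z^\circ\times(t_0,t_1]$. A subsequence of the functions $f$ converges too, and Fatou's lemma gives the integral inequality.

Finally, the local metric bound gives $|\Delta f_0|\le C(f_0)$. Hence $|e^{-(t-t_0)}f-f_0|\le C(f_0)(t-t_0)$, which gives the initial value. ∎

## 4. Uniform estimates in the orbit closure

Consider the closure of the $G$-orbit of $(X,kB)$ in the product of the Hilbert scheme and the Chow variety. It embeds equivariantly in the projectivization of a representation of $G$. Let $\mathcal U$ be the set of its points $(Z,kB_Z)$ for which $(Z,B_Z)$ is a log Fano pair embedded by $|-k(K_Z+B_Z)|$. It contains $X$, $W$ and $Y$.

The set $\mathcal U$ is open. Indeed, normality is an open condition. Over a resolution $S$ of the locus with normal fibres, we have a family $(\mathcal X,\mathcal B)$. The class $k(K_{\mathcal X/S}+\mathcal B)+\mathcal O(1)$ is trivial on the generic fibre. Since the fibres are integral and $S$ is smooth, it is pulled back from $S$. The klt condition is then open by inversion of adjunction. Completeness of the linear system is open by Kawamata–Viehweg vanishing.

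If $Z_i\to Z$ in $\mathcal U$, the convergence is smooth near compact subsets of $Z^\circ$. We use this to compare functions and tensors on different fibres.

**Lemma 4.1.** *Let $f:(\mathcal X,\mathcal B)\to S$ be a flat projective family of klt pairs over a smooth variety. Suppose $K_{\mathcal X/S}+\mathcal B$ is $\mathbb Q$-Cartier and carries a continuous metric. Then the masses of the adapted measures on the fibres are locally bounded on $S$.*

*Proof.* By Fatou's lemma it suffices to bound them over a dense Zariski open set. By [AK, Theorem 2.1] there are smooth modifications $S'\to S$ and $\mathcal X'\to\mathcal X_{S'}$, with simple normal crossing divisors $D'$ and $E$, such that $(\mathcal X',E)\to(S',D')$ is toroidal. We may assume that $E$ contains the preimages of $\mathcal B$ and of the nonsmooth locus of $f$.

Near a point of $\mathcal X'$, choose algebraic coordinates $z_j,w_l$ with $E=\{\prod z_j=0\}$. Let $A_j$ be the log discrepancy of $\{z_j=0\}$ for $(\mathcal X_{S'},\mathcal B+f^*D')$. The fibre measure is at most $C\prod|z_j|^{2A_j}|\Omega|^2$, where $\Omega$ generates the relative logarithmic canonical bundle. Let $M$ be the matrix of vanishing orders along the $z_j$ of the local equations of the components of $D'$.

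Consider the monomial valuation with rational weights $x\ge0$, $x\neq0$. Its log discrepancy is $A\cdot x$, and it restricts to the monomial valuation on $S'$ with weights $Mx$.

If $Mx=0$, then $A\cdot x>0$, because the generic fibre is klt. Otherwise, extract the restricted valuation as a divisor $D''$ by a toroidal blow-up of $S'$. This base change is crepant. By inversion of adjunction, the new pair is plt over the generic point of $D''$. So $A\cdot x\ge0$, with equality only if our valuation is a multiple of the order along $f^{-1}(D'')$. In that case $x$ is determined by $Mx$.

Thus all $A_j\ge0$, and the columns of $M$ with $A_j=0$ are linearly independent. The relative logarithmic cotangent bundle is therefore spanned by the forms $dz_j/z_j$ with $A_j>0$, together with the $dw_l$. Choose a local basis among these forms. Off $E$, the corresponding $n$ coordinates map each fibre étale to $\mathbb C^n$, with a bounded number of sheets. The fibre measure is dominated by the pullback of $C\prod|z_j|^{2A_j-2}$ times Lebesgue measure on a polydisc, the product running over the chosen $z_j$. This measure is finite. Properness completes the proof. ∎

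Let $\mathcal M$ be the set of *states* $(Z,\varphi)$, where $Z\in\mathcal U$ and $\varphi$ is $\omega_{FS}$-psh on $Z$. Convergence in $\mathcal M$ means that $Z_i\to Z$ and $\varphi_i\to\varphi$ in $L^1_{\rm loc}(Z^\circ)$.

**Lemma 4.2.** *Let $\mathcal K\subset\mathcal U$ be compact.*

1. *If $Z_i\to Z$ in $\mathcal U$, then $\nu_{Z_i}\to\nu_Z$ smoothly on compact subsets of $Z^\circ$. In particular, no mass is lost.*
2. *The states over $\mathcal K$ with $\sup\varphi=0$ form a compact set. They satisfy $\int e^{-\alpha\varphi}d\nu\le C$ for some $\alpha,C>0$.*
3. *If $(Z_i,\varphi_i)\to(Z,\varphi)$ and $\varphi$ is bounded, then $\limsup_i\int e^{-p\varphi_i}d\nu_{Z_i}<\infty$ for every $p>0$.*

*Proof.* Near a given $Z\in\mathcal U$, choose a linear projection $\pi$ to $\mathbb P^n$ whose centre misses all nearby fibres. Let $\omega'$ be $1/k$ times the Fubini–Study form of $\mathbb P^n$.

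Up to a bounded positive factor, the ratio of $\pi^*\omega'^n$ to the adapted measure is $|J|^{2/k}$. Here $J$ is a holomorphic section on the family, given by the $k$-th power of the Jacobian, and it vanishes identically on no fibre. Adding a small multiple of $\operatorname{div}J$ to the boundary preserves the klt condition. By Lemma 4.1, the densities $\nu/\pi^*\omega'^n$ are uniformly bounded in $L^{1+\sigma}(\pi^*\omega'^n)$ for some $\sigma>0$. This prevents concentration of mass and proves (1).

After adding a fixed smooth function, we may regard the potentials as $\pi^*\omega'$-psh. Normalize them by $\sup\varphi_i=0$. The maximum of $\varphi_i$ over the fibres of $\pi$ defines an $\omega'$-psh function on $\mathbb P^n$ with supremum zero. These functions cannot tend to $-\infty$ on an open set. So $\varphi_i$ cannot tend to $-\infty$ locally uniformly on the connected manifold $Z^\circ$. A subsequence therefore converges in $L^1_{\rm loc}$, and the limit extends to $Z$ by normality.

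The sums over fibres $\pi_*\varphi_i$ are uniformly quasi-psh and converge in $L^1(\mathbb P^n)$ to $\pi_*\varphi$. They satisfy $\pi^*\pi_*\varphi_i\le\varphi_i$. Skoda's uniform integrability theorem on $\mathbb P^n$ and Hölder's inequality give the integral bound in (2).

Suprema also pass to the limit. Indeed, the argument with fibre maxima and Hartogs' lemma applies locally, to the branched cover given by $\pi$ near any point of $Z$. This completes (2).

If $\varphi$ is bounded, so is $\pi_*\varphi$. The semicontinuity theorem of Demailly–Kollár [DK] and Hölder's inequality then give (3). ∎

In particular, $\sup\varphi\le\int\varphi\,d\nu+C$ over $\mathcal K$, and $\int\varphi\,d\nu$ is continuous on $\mathcal M$. The topology of $\mathcal M$ is metrizable: it is that of convergence of $Z$ together with weak convergence of $e^\varphi\nu_Z$.

**Lemma 4.3.** *Let $(Z_i,\varphi_i)$ be states over $\mathcal K$, with each $\varphi_i$ bounded and $\sup\varphi_i=0$. Suppose that $\epsilon_i\to0$ and*
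$$\mathrm{MA}(\varphi_i)(A)\le C_0\,\nu(A)^{1/2}+\epsilon_i$$
*for all Borel sets $A$. Then $\nu\{\varphi_i<-C\}\to0$ for some $C=C(\mathcal K,C_0)$. In particular, a single potential satisfying the hypothesis with $\epsilon_i=0$ is at least $-C$.*

*Proof.* This is Kołodziej's iteration, as in [EGZ]. Lemma 4.2(2) and the Alexander–Taylor inequality give $\nu\le C\operatorname{Cap}^4$ uniformly. For $0<r\le1$,
$$r^n\operatorname{Cap}\{\varphi_i<-s-r\}\le\mathrm{MA}(\varphi_i)\{\varphi_i<-s\}.$$
So the decreasing function $F(s)=\limsup_i\operatorname{Cap}\{\varphi_i<-s\}^{1/n}$ satisfies
$$rF(s+r)\le C_1F(s)^2,\qquad F(s+1)^n\le Ce^{-\alpha s/2}.$$
Choose $s_0$ with $F(s_0)\le1/(2C_1)$. Iterating with $r=1,\frac12,\frac14,\dots$ gives $F(s_0+2)=0$. ∎

**Proposition 4.4.** *Let $(Z_i,\varphi_i)\to(Z,\varphi)$, with $\varphi_i$ continuous and $\varphi$ bounded. Let $\varphi_{i,t}$ be the flow from $\varphi_i$.*

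*On each compact subinterval of $(0,\infty)$, the $\varphi_{i,t}$ are uniformly bounded for large $i$. A subsequence converges smoothly on compact subsets of $Z^\circ\times(0,\infty)$ to a flow $(\varphi_t)_{t>0}$. Moreover $H(\varphi_{i,t})\to H(\varphi_t)$, and $\varphi_t\to\varphi$ in $L^1$ as $t\to0$. If $\varphi$ is continuous, the limit is the flow from $\varphi$.*

*Proof.* Subtracting a constant, assume $\varphi_i\le0$. Jensen's inequality and (2.1) give
$$\int\varphi_{i,t}\,d\nu\le e^t\int\varphi_i\,d\nu.\tag{4.1}$$
This bounds $\varphi_{i,t}$ above.

For the lower bound we use a subsolution as in [GZ]. Fix $\tau>0$ and put $p=1+1/\tau$. Solve
$$\mathrm{MA}(\psi_i)=\frac{e^{-p\varphi_i}\nu}{\int e^{-p\varphi_i}d\nu},\qquad\sup\psi_i=0.$$
By Lemmas 4.2(3) and 4.3, for large $i$ we have $\psi_i\ge-C$ and $\mathrm{MA}(\psi_i)\ge\nu/C$.

Let $c(0)=0$ and $c'=c+C_1-n\log(t/\tau)$. For $0\le t\le\tau$, consider
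$$(1-t/\tau)\varphi_i+(t/\tau)\psi_i-c(t).$$
Its Monge–Ampère measure is at least $(t/\tau)^n\mathrm{MA}(\psi_i)$. Substituting into (2.1) and using $\varphi_i\le0$ shows that it is a subsolution for large $C_1$. Hence $\varphi_{i,\tau}\ge-C$, and
$$\varphi_{i,t}\ge\varphi_i-o(1)\quad\text{as }t\to0,\text{ uniformly for large }i.\tag{4.2}$$
For $t\ge\tau$, use a subsolution of the form $\psi_i+C_2-C_3e^t$.

Proposition 3.1 now bounds the metrics below and their volume forms above on compact subsets of $Z^\circ$. Interior estimates [ShW] give smooth subconvergence. The Ricci potentials are uniformly bounded, so $H=-\int u\,d\mu$ converges by Lemma 4.2(1).

Passing to the limit in (4.1) and (4.2) gives $\varphi_t\to\varphi$ in $L^1$. If $\varphi$ is continuous, (4.2) and Hartogs' lemma make this convergence uniform, and (P2) applies. ∎

**Lemma 4.5.** *Let $\mathbb T\subset G$ be the complexification of a torus in $U(N)$, and let $\zeta\in\operatorname{Lie}\mathbb T$ be Hermitian. Then $\mathrm{DH}_{\mathcal F_\zeta}$ and $\mathcal H(Z,\zeta)$ are constant on each connected component of the fixed locus $\mathcal U^{\mathbb T}$.*

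*Proof.* The weight multiplicities on $H^0(Z,\mathcal O(m))$ are locally constant, by flatness and vanishing. So the DH measure is locally constant.

The integral $\int\theta_\zeta\,d\nu_Z$ is linear in $\zeta$ and continuous in $Z$. It vanishes for the canonical linearization of $-k(K_Z+B_Z)$, and the given linearization differs from that one by a character. So it takes values in a lattice of linear forms, and is locally constant. ∎

In particular, $\mathcal H(W,\xi)=\mathcal H(Y,\xi)=h$, and $H^{\rm NA}(\mathcal F)=-h$.

## 5. The functional $H$

**Lemma 5.1.** *Along a flow, $H$ is nonincreasing for $t>0$. If its derivative vanishes at $t_0>0$, then $\phi_{t_0}$ is a soliton, and for $t\ge t_0$ the flow is its pullback by the automorphisms generated by $\operatorname{Re}\nabla^{1,0}u$.*

*Proof.* Put $f=u-\int u\,d\mu$. Then $\dot u=\Delta u+f$ and $\dot\mu=-f\mu$. Proposition 3.1 and (3.1) justify integration by parts, which gives
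$$-\frac{dH}{dt}=\|\bar\partial f\|^2-\|f\|^2,$$
with norms in $L^2(\mu)$.

We use Hörmander's estimate and its equality case, in the spirit of [Be]. Exhaust an affine Zariski open subset of $Z^\circ$ by smooth strictly pseudoconvex domains $\Omega_j$. Let $\alpha=\bar\partial f$. The minimal solution of $\bar\partial f_j=\alpha$ on $\Omega_j$ is $f_j=\bar\partial^*\beta_j$, with $\bar\partial\beta_j=0$. Since $\operatorname{Ric}(\omega)+dd^cu=\omega$, the Morrey–Kohn–Hörmander formula gives
$$\langle\alpha,\beta_j\rangle=\|f_j\|^2\ge\|\beta_j\|^2+\|\bar\nabla\beta_j\|^2.$$
Hence, on $\Omega_j$,
$$\|\alpha-\beta_j\|^2+\|\bar\nabla\beta_j\|^2\le\|\alpha\|^2-\|f_j\|^2.$$

A weak limit of the $f_j$ differs from $f$ by an $L^2(\mu)$ holomorphic function. Because $B_Z\ge0$, this function extends over $Z_{\rm reg}$, and it is constant by normality. So $\liminf\|f_j\|\ge\|f\|$. It follows that $\|f\|\le\|\bar\partial f\|$, and that equality forces $\bar\nabla\alpha=0$.

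In the equality case, $V=\nabla^{1,0}u$ is holomorphic on $Z^\circ$. By Proposition 3.1 it is bounded with respect to $\omega_{FS}$. It therefore extends to $Z_{\rm reg}$, and then to $Z$ by normality.

On $Z^\circ$, the field $\operatorname{Im}V$ preserves $\omega$ and $u$. Its flow thus preserves $\mu$, and hence preserves $B_Z$, which is determined by the poles of $\mu$ on $Z_{\rm reg}$. So $\phi_{t_0}$ is a soliton. The last assertion follows from uniqueness in (P2). ∎

Put $\mathcal L(\phi)=-\log\int e^{-\phi}$. The next lemma combines Berndtsson's convexity theorem with a least-action principle (compare [Le]).

**Lemma 5.2.** *Let $\phi\in\mathcal P(X)$, and let $(\psi_t)_{0\le t\le T}$ be a path in $\mathcal P(X)$ with $\psi_0\ge\phi$. Suppose that on $X^\circ$ the path is $C^1$ in $t$ with bounded derivative, that $\mathrm{MA}(\psi_t)$ is continuous in total variation, and that $\int e^{-\dot\psi_t}\mathrm{MA}(\psi_t)=1$. Then there is a bounded Borel function $g$ with*
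$$g\le\frac{\psi_T-\phi}T,\qquad \int g\,d\mu_\phi\le\frac{\mathcal L(\psi_T)-\mathcal L(\phi)}T,\qquad \int e^{-g}\,\mathrm{MA}(\phi)\le1.$$

*Proof.* Let $(\gamma_t)_{0\le t\le T}$ be the bounded weak geodesic from $\phi$ to $\psi_T$, and let $g$ be its right derivative at $0$. The first inequality is convexity in $t$. The second is convexity of $\mathcal L(\gamma_t)$ [Be, BBEGZ].

For the third, let $E$ be the Monge–Ampère energy. Let $P(a,b)$ be the largest psh metric below $\min(a,b)$. We use the standard inequalities
$$\int(a-b)\,\mathrm{MA}(a)\le E(a)-E(b)\le\int(a-b)\,\mathrm{MA}(b),$$
$$\mathrm{MA}(P(a,b))\le\mathbf 1_{\{P(a,b)=a\}}\mathrm{MA}(a)+\mathbf 1_{\{P(a,b)=b\}}\mathrm{MA}(b).$$
For the second of these, see [DDL].

Put $P_\lambda=P(\phi,\psi_T-\lambda T)$. The subgeodesic $P_\lambda+\lambda t$ lies below $\gamma_t$, so $g\ge\lambda$ on $\{P_\lambda=\phi\}$. Hence, for $\lambda<\lambda'$,
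$$E(P_\lambda)-E(P_{\lambda'})\ge T(\lambda'-\lambda)\,\mathrm{MA}(P_\lambda)\{P_\lambda=\psi_T-\lambda T\}\ge T(\lambda'-\lambda)\,\mathrm{MA}(\phi)\{g<\lambda\}.$$
Since $P_\lambda=\phi$ for $\lambda\ll0$, summing over fine partitions gives
$$E(\phi)-E(P_\lambda)\ge T\int(\lambda-g)_+\,\mathrm{MA}(\phi).$$

The same two inequalities give
$$E(P(\phi,a))-E(P(\phi,b))\le\int(a-b)_+\,\mathrm{MA}(b).$$
Apply this to consecutive points of the path $\psi_t-\lambda t$, and refine the partition. Since $P(\phi,\psi_0)=\phi$, we get
$$E(\phi)-E(P_\lambda)\le\int_0^T\!\!\int(\lambda-\dot\psi_t)_+\,\mathrm{MA}(\psi_t)\,dt.$$
Integrate both estimates against $e^{-\lambda}d\lambda$, using $\int(\lambda-x)_+e^{-\lambda}d\lambda=e^{-x}$. ∎

We apply this with the entropy inequality: for every bounded Borel function $F$,
$$\int F\,d\mu_\phi\le H(\phi)+\log\int e^F\,\mathrm{MA}(\phi).\tag{5.1}$$

**Proposition 5.3.** *For every flow $\psi_t$ on $X$, every $\phi\in\mathcal P(X)$ and every $T>0$,*
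$$H(\psi_T)\le H(\phi)+\frac{\operatorname{osc}(\psi_0-\phi)}T.$$
*Consequently $H(\psi_t)\le H(\psi_0)$, and $H(\psi_t)\to\inf H$. Every nonempty set $\{H<c\}\subset\mathcal P(X)$ is path connected in the uniform topology.*

*Proof.* Adjust constants so that $\dot\psi_t=u_t$. Then $\int e^{-\dot\psi}\mathrm{MA}(\psi)=1$ and $\frac d{dt}\mathcal L(\psi_t)=-H(\psi_t)$.

Apply Lemma 5.2 on $[\tau,T]$, after adding a constant so that $\inf(\psi_\tau-\phi)=0$. With $F=-g$, (5.1) gives
$$\int_\tau^TH(\psi_t)\,dt\le(T-\tau)H(\phi)+\operatorname{osc}(\psi_\tau-\phi).$$
Use Lemma 5.1 and let $\tau\to0$. This proves the inequality and its first two consequences.

Given two points of $\{H<c\}$, flow both for a time $T$, and join the endpoints by the time-$T$ flow of the straight segment between them. For large $T$, the whole path lies in $\{H<c\}$. ∎

**Proposition 5.4.** *Every $\phi\in\mathcal P(X)$ satisfies $H(\phi)\ge h$. There is a constant $C$, independent of $\phi$, such that for every Borel set $A$,*
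$$\mathrm{MA}(\phi)(A)\le C\big(\mu_\phi(A)+H(\phi)-h\big).$$

*Proof.* Apply Lemma 5.2 to $\psi_t=g_t^*\phi_{FS}+c(t)$, with $c$ chosen so that the hypotheses hold. Then $|\dot\psi_t|\le C_0$, where $C_0$ depends only on $\xi$. By Lemma 4.2(1),
$$\frac d{dt}\mathcal L(\psi_t)=-\mathcal H(g_tX,\xi)\longrightarrow-\mathcal H(W,\xi)=-h.$$
As $T\to\infty$ with $\phi$ fixed, we therefore have $g\le C_0+o(1)$ and $\int g\,d\mu_\phi\le-h+o(1)$.

The measure $m=e^{-g}\mathrm{MA}(\phi)$ has mass at most one. Taking $F=-g-\mathbf 1_A$ in (5.1) gives
$$h-o(1)-\mu_\phi(A)\le H(\phi)-(1-e^{-1})\,m(A).$$
Also $\mathrm{MA}(\phi)\le e^{C_0+o(1)}m$. Let $T\to\infty$. The case $A=\emptyset$ gives $H(\phi)\ge h$, and the general case gives the second assertion. ∎

## 6. The limit is isolated

**Proposition 6.1.** *The orbit $U(N)\cdot Y$ has a neighbourhood $\mathcal N\subset\mathcal U$ with the following property. Suppose $Z\in\mathcal N$ carries a soliton with $H=h$, whose vector field is induced by a Hermitian matrix $\zeta$. Then $(Z,B_Z,\zeta)\cong(Y,B_Y,\xi)$.*

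*Proof.* We first record an elementary fact.

$(*)$ *If a filtration $\mathcal G$ is equivalent to a weight filtration $\mathcal F_\zeta$, then $\operatorname{ord}_{\mathcal G}\le\operatorname{ord}_{\mathcal F_\zeta}$ on $R_1$.*

Fix $\epsilon>0$. Using bases compatible with both filtrations, equivalence gives subspaces $S_l\subset R_l$ of dimension $(1-o(1))\dim R_l$ on which the two orders differ by at most $\epsilon l$. Suppose that $s\in R_1$ has $\operatorname{ord}_{\mathcal G}s>\operatorname{ord}_{\mathcal F_\zeta}s+3\epsilon$. The function $\operatorname{ord}_{\mathcal F_\zeta}$ is additive on products. So the two orders differ by more than $2\epsilon l$ on every nonzero element of $s^lS_l$. But $s^lS_l\cap S_{2l}\ne0$ for large $l$, by counting dimensions. This contradiction proves $(*)$.

Now suppose the proposition fails. Then there are counterexamples $(Z_j,\zeta_j)$ with $Z_j$ approaching $U(N)\cdot Y$.

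**Step 1: the vector field is $\xi$.** Diagonalize the $\zeta_j$ and pass to a subsequence. After unitary transformations, $Z_j\to Y$ and all $\zeta_j$ lie in the Lie algebra of one maximal torus.

A torus acting linearly on a projective space has only finitely many stabilizers. So we may assume that the identity component $\mathbb T$ of the stabilizer of $Z_j$ in this torus is independent of $j$. Then $\mathbb T$ fixes $Y$, and for large $j$ the points $Z_j$ and $Y$ lie in the same component of $\mathcal U^{\mathbb T}$. By Lemma 4.5 and (2.2),
$$\mathcal H(Y,\zeta_j)=\mathcal H(Z_j,\zeta_j)=h.$$

Thus $\mathcal F_{\zeta_j}$ and $\mathcal F_\xi$ both minimize $H^{\rm NA}$ on $Y$. After adding a scalar to $\zeta_j$, they agree in degree one, by (K1) and $(*)$. A Hermitian matrix is determined by its weight filtration, so $\zeta_j=\xi$.

Fix a large $j$ and write $Z=Z_j$.

**Step 2: $\mathcal F$ specializes to $\mathcal F_\xi$ in degree one.** Choose a smooth pointed curve $(C,0)$ and a family $Z_c$ in $\mathcal U$ with $Z_0=Z$ and $Z_c=a_cX$ for $c\ne0$, where $a:C\setminus\{0\}\to G$.

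Transport $\mathcal F$ to the fibres over $c\ne0$, and extend its pieces across $0$ as subbundles. This defines a multiplicative filtration $\mathcal G$ of $R(Z)$ with the same jumping numbers as $\mathcal F$. Lower semicontinuity of log canonical thresholds, applied in each degree, gives $L^{\rm NA}(\mathcal G)\le L^{\rm NA}(\mathcal F)$. Hence $H^{\rm NA}(\mathcal G)\le-h$, and $\mathcal G$ is a minimizer on $Z$ by (2.2).

By (K1), $\mathcal G$ is equivalent to a translate of $\mathcal F_\xi$. The two filtrations have the same DH measure by Lemma 4.5, so the translation is zero. They also have the same jumping numbers on $R_1$, namely the eigenvalues of $\xi$. By $(*)$, they agree on $R_1$.

**Step 3: $W$ degenerates equivariantly to $Z$.** By Step 2, we can multiply $a_c$ on the left by elements tending to the identity so that $a_c$ preserves the weight filtration of $\xi$ on linear forms. Then $g_ta_cg_t^{-1}$ converges to an element of $G_\xi$ as $t\to\infty$. Hence
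$$W_c:=\lim_{t\to\infty}g_tZ_c\in G_\xi\cdot W.$$

In the projective space containing $\mathcal U$, the points $W$, $W_c$, $Y$ and $Z$ all lie in the same eigenspace of $\xi$. For $Z$ this holds because it is a fixed point close to $Y$. The limit $W_c$ is therefore the projection of $Z_c$ to this eigenspace. Since $Z_c\to Z$, we get $W_c\to Z$. So $Z\in\overline{G_\xi\cdot W}$.

The stabilizer of $Z$ in $G_\xi$ is reductive by (K4). A point with reductive stabilizer in an orbit closure is the limit of a point of that orbit under a one-parameter subgroup. This is a standard consequence of Luna's slice theorem [Do], also used in [CSW].

Thus $Z$ is the central fibre of a $\xi$-equivariant special test configuration of $W$. The triple $(Z,B_Z,\xi)$ is K-polystable by (K4). By (K3) it is isomorphic to $(Y,B_Y,\xi)$, a contradiction. ∎

## 7. Proof of Theorem B

Call a state with bounded potential *normalized* if $\int\varphi\,d\nu=0$ and the coordinates are orthonormal for $L^2(k\phi,\mu_\phi)$ up to a common factor. Each $\phi\in\mathcal P(X)$ determines one $U(N)$-orbit of normalized states. This orbit depends continuously on $\phi$ in the uniform topology. Let $\mathcal O$ be the orbit determined in the same way by $(Y,\phi_Y)$.

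By Lemma 4.2, we can choose a $U(N)$-invariant open neighbourhood $\mathcal V$ of $\mathcal O$ in $\{\int\varphi\,d\nu=0\}$ with two properties:

* $\overline{\mathcal V}$ lies over a compact subset of $\mathcal N$;
* $\int e^{-2\varphi}d\nu\le C$ on $\overline{\mathcal V}$.

**Claim 1.** *If $H(\phi_i)\to h$ and the normalized states $(X_i,\varphi_i)$ lie in $\overline{\mathcal V}$, then they converge to $\mathcal O$.*

Pass to a subsequence converging to $(Z,\varphi)$. By Jensen's inequality, $\int e^{-\varphi_i}d\nu\ge1$. Cauchy–Schwarz then gives $\mu_{\phi_i}(A)\le C\nu(A)^{1/2}$. Proposition 5.4 and Lemma 4.3 show that $\varphi$ is bounded.

Proposition 4.4 now yields a limit flow $\varphi_t$ on $Z$. Since
$$h\le H(\varphi_{i,t})\le H(\varphi_i)\to h,$$
we have $H(\varphi_t)=h$ for all $t>0$. By Lemma 5.1, this flow consists of pullbacks of one soliton by a one-parameter group of automorphisms. Letting $t\to0$ shows that $\varphi$ is itself a soliton with $H=h$.

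By Lemma 4.2(3), the Gram matrices of the coordinates converge. So $(Z,\varphi)$ is normalized. The imaginary part of the soliton field, suitably lifted to $kL$, preserves $\phi$ and $\mu_\phi$. It therefore acts unitarily, so the soliton field is induced by a Hermitian matrix. Proposition 6.1 and uniqueness of solitons give $(Z,\varphi)\in\mathcal O$. This proves Claim 1.

**Claim 2.** *There are $\phi_i\in\mathcal P(X)$ with $H(\phi_i)\to h$ whose normalized states converge to $\mathcal O$.*

Choose $X_i\in G\cdot X$ converging to $Y$. By (P1) and a diagonal argument, there are continuous potentials with $(X_i,\varphi_i)\to(Y,\varphi_Y)$. By Proposition 4.4, their time-one flows are uniformly bounded and converge to $g_1^*\phi_Y$ up to a constant, and their values of $H$ tend to $h$. Their Gram matrices converge to a positive definite matrix. So their normalized states converge to $\mathcal O$. This proves Claim 2.

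Claim 2 and Proposition 5.4 give $\inf H=h$.

By Claim 1, there is $\epsilon>0$ such that no metric in $\{H<h+\epsilon\}$ has its normalized states on $\partial\mathcal V$. This sublevel set is connected by Proposition 5.3. By Claim 2 it contains a metric whose states lie in $\mathcal V$. Hence all its normalized states lie in $\mathcal V$. Claim 1 therefore applies to every minimizing sequence. ∎

## 8. Proof of Theorem A

By Proposition 5.3 and Theorem B, we can choose normalized states of $\phi_{t-1}$ that converge to $(Y,\varphi_Y)$ as $t\to\infty$.

Let $t_i\to\infty$. By Proposition 4.4, the flows from these states at times $t_i-1$ are uniformly bounded on $[\frac14,2]$. They converge smoothly on compact subsets of $Y^\circ$ to the soliton flow $g_s^*\omega_Y$, where $s$ is the shifted time. Proposition 3.1 applies to them with uniform constants on $[\frac12,\frac32]$.

Evaluating at $s=1$ and composing the embeddings with $g_1$ proves part (2). It also bounds $u$, $\nabla u$ and $\operatorname{Scal}=n-\Delta u$ for large $t$. Bounded ranges of $t\ge1$ are covered directly by Proposition 3.1. It remains to control distances.

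### Sobolev inequality and diameter

We use an auxiliary Monge–Ampère equation, as in [GPSS, GT]. Let $\omega$ be a time slice of one of these flows with $s\in[\frac12,\frac32]$, or of their limit. Put $m=\mathrm{MA}(\varphi)$, so that $m\le C\nu$.

Let $F\ge0$ be bounded, with $\int F^{2n}dm\le1$. Solve $\mathrm{MA}(\psi)=(F^n+c)\,m$, where $c\in[0,1]$ makes the total mass one and $\sup\psi=0$. By Lemma 4.3, $w=\psi-\varphi$ is uniformly bounded. The arithmetic–geometric mean inequality gives $\Delta w\ge n(F-1)$ weakly on $Z^\circ$.

Testing with $f^2e^w$, for $f\in C_c^\infty(Z^\circ)$, gives
$$n\int f^2e^w(F-1)\,dm\le\int e^w|\nabla f|^2\,dm.$$
Taking the supremum over $F$ yields
$$\|f\|_{L^{4n/(2n-1)}(m)}^2\le C\int(|\nabla f|^2+f^2)\,dm.\tag{8.1}$$

By (3.1), this extends to bounded Lipschitz functions on $Z^\circ$. The usual iteration with distance cutoffs then gives
$$m(B(x,r))\ge cr^{4n}\qquad(x\in Z^\circ,\ 0<r\le1).\tag{8.2}$$
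Since $Z^\circ$ is connected and has mass one, its diameter is uniformly bounded and its completion is compact. The same argument applies on bounded ranges of $t\ge1$. This finishes part (1).

### Gromov–Hausdorff convergence

Normalize lengths so that $\sup|\nabla f|$ is the Lipschitz constant of $f$. Let $d_i$ be the distance of the $i$-th flow at $s=1$. Let $d^s$ be the distance of $(Y^\circ,g_s^*\omega_Y)$.

Given $r>0$, choose a compact set $K\subset Y^\circ$ whose complement has mass much smaller than $cr^{4n}$. By (8.2), $K$ is $r$-dense in $Y^\circ$, and its image is $r$-dense in $X_i^\circ$ for large $i$. It therefore suffices to prove that $d_i(x,y)\to d^1(x,y)$ for $x,y\in Y^\circ$.

Smooth convergence gives $\limsup d_i(x,y)\le d^1(x,y)$. For the reverse inequality we must rule out short paths near the singular set.

Fix a small $\tau>0$ and put $\lambda=1+\tau$. Choose a smooth function $\bar f$ on $Y^\circ$ that is within $\tau$ of $d^{1-\tau}(x,\cdot)$ and has $|\nabla\bar f|\le\lambda$ at time $1-\tau$. By (3.1), the function $f_0=\chi_j\bar f$ makes
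$$\int(|\nabla f_0|-\lambda)_+\,dm$$
arbitrarily small for large $j$. Transplant $f_0$ to $X_i^\circ$, and let $f_i$ be the solution on $[1-\tau,1]$ given by Proposition 3.2.

Consider
$$F_i=\big(e^{-(s-1+\tau)/2}|\nabla f_i|-\lambda\big)_+.$$
This function is bounded, by Proposition 3.2 applied with a level above $\sup|\nabla f_0|$. The Bochner computation in Section 3, with $\kappa=0$, gives $\Box F_i\le0$ on $X_i^\circ$.

The cutoffs (3.1) justify Moser iteration for bounded subsolutions. Using (8.1) and the bound on $\Delta v$, we obtain
$$\sup F_i(1)\le C_\tau\sup_s\int F_i\,dm\le C_\tau'\int(|\nabla f_0|-\lambda)_+\,dm.$$
The constants do not depend on $i$ or $j$. Choosing first $j$ and then $i$ large, we find that $f_i(\cdot,1)$ is $(1+C\tau)$-Lipschitz for $d_i$.

Near $x$ and $y$ the metrics are uniformly smooth, the $f_i$ are uniformly bounded, and their initial values are uniformly Lipschitz. Local parabolic barriers give
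$$|f_i(\cdot,1)-\bar f|\le o_\tau(1)$$
at these two points, where $o_\tau(1)\to0$ as $\tau\to0$, independently of large $j$ and $i$. Hence
$$(1+C\tau)\liminf_id_i(x,y)\ge d^{1-\tau}(x,y)-o_\tau(1).$$
Finally, $d^{1-\tau}(x,y)=d^1(g_{-\tau}x,g_{-\tau}y)\to d^1(x,y)$ as $\tau\to0$.

So $d_i\to d^1$. The metric $g_1^*\omega_Y$ is isometric to $\omega_Y$, and the sequence $t_i\to\infty$ was arbitrary. This proves part (3). ∎
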